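\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\let\Re\relax \let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CC{\mathcal{C}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\Q{\mathcal{Q}}
\def\SC{\mathcal{S}}
\def\g{\mathfrak{g}}
\def\al{\alpha}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\vf{\varphi}

\begin{document}

\begin{center}
{\bf\Large Spectral transform of the modular $q$-Toda chain\\[4pt] for an arbitrary root system}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
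\end{center}

\begin{abstract}
We solve the joint spectral problem for the open $q$-Toda chain of a simple Lie algebra with $q=e^{\pi\imath b^2}$ and for its Langlands dual chain. For every root system and every $b>0$ we construct the wave functions and prove that they define a unitary transform onto the $L_2$ space of the Weyl chamber with Sklyanin measure. We also obtain an inversion formula, canonical self-adjoint Hamiltonians and a factorized scattering operator. Earlier results of this kind cover type $A$.
\end{abstract}

\tableofcontents

\section{Introduction}

{\bf 1.} The open $q$-Toda chain is a family of commuting difference operators attached to a simple Lie algebra $\g$ of rank $r$. It was introduced by Ruijsenaars \cite{Ru} in type $A$ and by Etingof \cite{E} and Sevostyanov \cite{Se} in general. For $\g=\mathfrak{sl}_2$ the Hamiltonian is
\begin{equation}\label{L}
L=e^{2\pi bk}+e^{-2\pi bk}+e^{-2\pi b(k+s)},\qquad k=\frac{1}{2\pi\imath}\,\partial_s .
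\end{equation}
For $b>0$ the Hamiltonians are symmetric in $L_2(\R^r)$. They commute with a second family, in which $b$ is replaced by $b^{-1}$ and roots by coroots. The problem is to find the joint spectral decomposition of the two families.

For the differential Toda chain the answer is the Whittaker--Plancherel theorem, which is known for all root systems \cite{STS,W}; see \cite{BDK1,BDK2} for recent work on the differential chain of type $BC$. For the difference chain, eigenfunctions are known in all types as formal series or for $|q|\neq1$ \cite{C,FFJMM,BF}. On the unit circle these series have small denominators and do not provide wave functions on $\R^r$.

For real $b$ the rank one problem was solved by Kashaev \cite{Kas}, see also \cite{FT}. Kharchev, Lebedev and Semenov-Tian-Shansky \cite{KLS} found the wave functions of type $A$, and Schrader and Shapiro \cite{SS2} proved unitarity of the corresponding transform. Their theorem is the analytic input in the decomposition of tensor products of positive representations of $U_q(\mathfrak{sl}_n)$ \cite{SS1}, and in their approach to the modular functor conjecture of Fock and Goncharov \cite{FG}. These works use Baxter operators and explicit recursive integrals. To our knowledge, outside type $A$ neither the wave functions nor the Plancherel theorem have been established. The purpose of this paper is to establish both for all types.

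\smallskip
{\bf 2.} Our main object is the unitary \emph{Dehn twist} operator
\begin{equation*}
U=\Phi(x)\,e^{-\pi\imath p^2},\qquad p=\frac{1}{2\pi\imath}\nabla,
\end{equation*}
where $\Phi$ is a product of quantum dilogarithms, one for each simple root. In type $A$ it appears in \cite{Kas,SS2}. Its formal version for all types underlies the fermionic recursion of \cite{FFJMM}, see also \cite{DK}.

For each regular $\la\in\R^r$ we construct a smooth bounded eigenfunction $\Psi_\la(x)$ of $U$ (Theorem~\ref{T1}). It is Weyl group invariant in $\la$, decays outside the dominant chamber $\CC$, and inside $\CC$ behaves as
\begin{equation*}
\Psi_\la(x)\sim\sum_{w\in W}c(w\la)\,e^{2\pi\imath\,w\la\cdot x},
\end{equation*}
where $c^{-1}$ is a product of double sine functions over positive roots. The transform with kernel $\overline{\Psi_\la(x)}$ is a unitary map from $L_2(\R^r)$ onto $L_2(\CC,\Delta)$, where
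\begin{equation}\label{Skl}
\Delta(\la)=\prod_{\al>0}4\sh(\pi b\,\al\cdot\la)\,\sh(\pi b^{-1}\al^\vee\cdot\la)
\end{equation}
is the Sklyanin measure (Theorem~\ref{T2}). It turns the Hamiltonians of both chains into multiplication by characters (Theorem~\ref{T3}).

\smallskip
{\bf 3.} Our approach has points in common with the treatment of the Ruijsenaars system by Belousov and Khoroshkin \cite{BK}. They regularize the completeness relation and remove the regularization by an estimate that comes from the symmetry of difference Hamiltonians on analytic test functions. They also write all identities with a bilinear form, so that the periods may be complex.

We use an estimate of this kind for the inversion formula \eqref{inv}, and complex periods in Proposition~\ref{P1}. Our main argument is based on the operator $e^{\pi\imath np^2}U^n$, which is unitary for each $n$. A Hamiltonian attached to short roots bounds the momentum of $U^nf$ uniformly in $n$ for analytic $f$ (Proposition~\ref{P2}). This allows us to pass to the limit $n\to\pm\infty$ by the smoothness method of Kato \cite{Kat} and Lavine \cite{La}. Complex periods are needed for the higher Hamiltonians, whose shifts cross the poles of $\Phi$. We prove that they commute with $U^n$ for small $b$, when no poles are met, and continue analytically in $b$ (Proposition~\ref{P1}).

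\smallskip
{\bf 4.} The wave functions are built by induction on the rank. We glue the wave functions of Levi subalgebras, in the manner of Harish-Chandra's constant terms, into an approximate eigenfunction. The error can be corrected either forward or backward in time. The two corrections agree because the Hamiltonians allow one to move a wave packet away from the vertex of the chamber. This is a version of the argument for factorized scattering due to Kulish \cite{Ku} and Parke \cite{P}.

The results concern real $b$, real $x$ and real regular $\la$. The difference equations for $\Psi_\la$ are proved in the weak sense, against entire test functions. We do not obtain a finite integral representation of $\Psi_\la(x)$ or its analytic continuation, both of which are available in type $A$.

\section{Notations}

Let $R$ be the root system of $\g$ in the Euclidean space $\R^r$. Denote by $\al_1,\dots,\al_r$ the simple roots, by $P$ the weight lattice and by $Q_+$ the set of nonnegative integer combinations of simple roots. Let $W$ be the Weyl group, $w_0$ its longest element and $\CC$ the open dominant chamber. We normalize $\al^2=2$ for short roots; in the simply laced case all roots are called short. Fix $b>0$ and put
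\begin{equation}
d_\al=\frac{\al^2}{2},\qquad \al^\vee=\frac{\al}{d_\al},\qquad \al^\circ=\frac{\al}{\sqrt{d_\al}},\qquad b_\al=b\sqrt{d_\al},\qquad q=e^{\pi\imath b^2}.
\end{equation}
For simple roots we write $d_i$, $b_i$, $q_i=q^{d_i}$, $s_i=\al_i^\circ\cdot x$ and $\mu_i=\mu\cdot\al_i^\vee$.

Let $S(z|b)$ be the double sine function with periods $b,b^{-1}$, see Appendix~\ref{A}. The function
\begin{equation}\label{phi}
\vf_b(s)=S\Bigl(\frac{b+b^{-1}}{2}-\imath s\,\Big|\,b\Bigr)\exp\Bigl(-\frac{\pi\imath}{2}\Bigl[s^2+\frac{b^2+b^{-2}}{12}\Bigr]\Bigr)
\end{equation}
is a form of Faddeev's quantum dilogarithm. It satisfies
\begin{equation}\label{phi-eq}
\vf_b=\vf_{1/b},\qquad \overline{\vf_b(\bar s)}=\vf_b(s)^{-1},\qquad \frac{\vf_b(s-\imath b/2)}{\vf_b(s+\imath b/2)}=1+e^{-2\pi bs}.
\end{equation}
Define
\begin{equation}
\Phi(x)=\prod_{i=1}^r\vf_{b_i}(s_i),\qquad \gamma(\la)=e^{-\pi\imath\la^2},\qquad c(\la)=\prod_{\al>0}S^{-1}(\imath\,\al^\circ\cdot\la\,|\,b_\al).
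\end{equation}
By \eqref{S-refl} we have $|c(\la)|^{-2}=\Delta(\la)$. The symbol $\gamma$ without argument means the operator $\gamma(p)$. The Dehn twist $U=\Phi\gamma$ is unitary in $L_2=L_2(\R^r)$. It is also an automorphism of the Schwartz space $\SC$ and of its dual $\SC'$.

The \emph{dual chain} is given by the data $\bigl(\sqrt d\,R^\vee,\,1/(b\sqrt d)\bigr)$, where $d=\max d_\al$. Passing to it keeps $\al^\circ$ and inverts $b_\al$. Hence $U$ and $c$ are the same for both chains.

We write $f(x)=\int d\la\,\hat f(\la)e^{2\pi\imath\la\cdot x}$ and $\langle x\rangle=(1+x^2)^{1/2}$. For $a>0$ let $\G_a$ be the space of functions holomorphic in the tube $|\Im x|<a$ and bounded by $Ce^{-2\pi a'|\Re x|}$ in every tube $|\Im x|\le a'<a$. The Fourier transform preserves $\G_a$. Our test functions form the space
\begin{equation}
\G=\bigcap_{a>0}\G_a .
\end{equation}
It is preserved by $\gamma$ and by the positive self-adjoint operators $e^\ell$, where $\ell$ is a real linear form in $x,p$. On $\G$ we have
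\begin{equation}\label{Weyl}
e^{\ell_1}e^{\ell_2}=e^{[\ell_1,\ell_2]/2}\,e^{\ell_1+\ell_2},\qquad \gamma\,x\,\gamma^{-1}=x-p .
\end{equation}
The space $\G$ is dense, in the graph norm, in any finite intersection of domains of the operators $e^\ell$. Indeed, $e^{-\ve x^2}e^{-\ve p^2}f\in\G$ for $f\in L_2$. Moving $e^\ell$ through the two Gaussians shifts their arguments by imaginary constants, and the shifted Gaussians still tend strongly to $1$ as $\ve\to0$.

Finally, let $\hat g\in C_c^\infty$ and let $K$ be a compact neighbourhood of its support. Integration by parts gives
\begin{equation}\label{free}
\|\gamma^ng\|_{L_2(\R^r\setminus nK)}=O(|n|^{-\infty}).
\end{equation}
By density it follows that for all $g\in L_2$
\begin{equation}\label{free2}
\bigl\|1_\CC(x)\,\gamma^ng-\gamma^n\,1_{\pm\CC}(p)\,g\bigr\|\to0,\qquad n\to\pm\infty .
\end{equation}

\section{Hamiltonians and Dehn twist}

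\subsection{Symmetries}

Put $y^\beta=e^{-2\pi b\,\beta\cdot x}$, $y_i=y^{\al_i}$ and $T^\mu=e^{2\pi b\,\mu\cdot p}$, so that $[T^\mu f](x)=f(x-\imath b\mu)$. We consider finite sums
\begin{equation}\label{H}
H=\sum_{\mu\in P}T^{\mu/2}\,h_\mu(y)\,T^{\mu/2},\qquad h_\mu(y)=\sum_{\beta\in Q_+}h_{\mu,\beta}\,y^\beta .
\end{equation}
By \eqref{Weyl} the operator $H'=\gamma H\gamma^{-1}$ has the same form, with coefficients
\begin{equation}\label{H'}
h'_\mu(y)=\sum_{\beta}h_{\mu-\beta,\beta}\,y^\beta .
\end{equation}
From \eqref{phi-eq} we get
\begin{equation}\label{a}
\frac{\Phi(x-\imath b\mu/2)}{\Phi(x+\imath b\mu/2)}=\frac{a_{-\mu}(y)}{a_\mu(y)},\qquad a_\mu(y)=\prod_{i:\,\mu_i<0}\ \prod_{j=1}^{|\mu_i|}\bigl(1+q_i^{|\mu_i|+1-2j}y_i\bigr).
\end{equation}
Therefore the identity of difference operators $H\Phi=\Phi H'$, which is the formal version of $HU=UH$, is equivalent to
\begin{equation}\label{rel}
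a_\mu\,h'_\mu=a_{-\mu}\,h_\mu,\qquad \mu\in P .
\end{equation}

Let $V=\bigoplus V_\mu$ be a finite dimensional irreducible $U_q(\g)$-module of type $1$ with generic $q$. Let $E_i^{(m)},F_i^{(m)}$ be the divided powers of Chevalley generators. For $\beta=\sum m_i\al_i$ put
\begin{equation*}
E^{(\beta)}=E_1^{(m_1)}\cdots E_r^{(m_r)},\qquad F^{(\beta)}=F_1^{(m_1)}\cdots F_r^{(m_r)} .
\end{equation*}
The \emph{Toda Hamiltonian} $H_V$ is the operator \eqref{H} with
\begin{equation}\label{HV}
h_{\mu,\beta}=\tr_{V_\mu}\bigl(F^{(\beta)}E^{(\beta)}\bigr).
\end{equation}
The divided powers preserve the integral form of $V$ and commute with its bar involution \cite[19.3]{Lu}. So these traces lie in $\Z[q,q^{-1}]$ and are invariant under $q\to q^{-1}$. We evaluate them at $q=e^{\pi\imath b^2}$, where they are real. Thus $H_V$ is symmetric on $\G$. Its part without $y$ is $\chi_V(p)$, where
\begin{equation}
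\chi_V(\la)=\sum_\mu\dim V_\mu\;e^{2\pi b\,\mu\cdot\la}.
\end{equation}
The two dimensional module of $\mathfrak{sl}_2$ gives the operator \eqref{L}.

\begin{lemma}\label{L1}
The operators $H_V$ satisfy \eqref{rel}.
\end{lemma}

\begin{proof}
Since $E_i$ commutes with $F_j$ for $i\ne j$,
\begin{equation*}
F^{(\beta)}E^{(\beta)}=\prod_{i=1}^rF_i^{(m_i)}E_i^{(m_i)},\qquad E^{(\beta)}F^{(\beta)}=\prod_{i=1}^rE_i^{(m_i)}F_i^{(m_i)},
\end{equation*}
where the products are taken in the same order and each factor preserves $V_\mu$. On $V_\mu$ we have \cite[23.1.3]{Lu}
\begin{equation*}
E_i^{(m)}F_i^{(m)}=\sum_{t=0}^m\genfrac[]{0pt}{}{\mu_i}{t}_{q_i}F_i^{(m-t)}E_i^{(m-t)} .
\end{equation*}
By the $q$-binomial theorem $\prod_i\sum_t\genfrac[]{0pt}{}{\mu_i}{t}_{q_i}y_i^t=a_{-\mu}/a_\mu$. Hence
\begin{equation*}
\sum_\beta y^\beta\,\tr_{V_\mu}\bigl(E^{(\beta)}F^{(\beta)}\bigr)=\frac{a_{-\mu}}{a_\mu}\,h_\mu .
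\end{equation*}
By cyclicity the trace on the left equals $h_{\mu-\beta,\beta}$.
\end{proof}

\begin{remark}
A finite solution of \eqref{rel} is determined by the numbers $h_{\mu,0}$. Indeed, if they vanish and $\beta$ is minimal with $h_{\cdot,\beta}\neq0$, then $h_{\mu-\beta,\beta}=h_{\mu,\beta}$ for all $\mu$, which contradicts finiteness. The fermionic recursion of \cite{FFJMM} says that the formal Whittaker function is an eigenfunction of the formal version of $U$. So $H_V$ are the Hamiltonians of Etingof and Sevostyanov in the gauge used there. The proofs below rely only on the definition \eqref{HV}.
\end{remark}

\begin{proposition}\label{P1}
For all $b>0$, $n\in\Z$ and $f,g\in\G$
\begin{equation}\label{comm}
\langle g,\,U^nH_Vf\rangle=\langle H_Vg,\,U^nf\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Write $H=H_V$ and let $H^t$ be obtained from $H$ by $p\to-p$. In terms of the bilinear form $(g,f)=\int dx\,gf$ the claim reads
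\begin{equation}\label{comm2}
(g,\,U^nHf)=(H^tg,\,U^nf),\qquad f,g\in\G .
\end{equation}
Now let $b$ vary in a complex neighbourhood of $(0,\infty)$. The vectors $Hf,H^tg\in L_2$ are holomorphic in $b$. By \eqref{S-as} the functions $\Phi^{\pm1}$ are bounded on $\R^r$ locally uniformly in $b$, so $U^{\pm1}$ are holomorphic families of bounded operators. Thus both sides of \eqref{comm2} are holomorphic. For fixed $n$ and $V$ it is enough to consider small $b>0$.

The operators $\gamma^{\pm1}$ map $\G_a$ to $\G_{a/2}$. By \eqref{phi-b} the operators $\Phi^{\pm1}$ map $\G_a$ to $\G_{a/(2r+1)}$ for $a\le1$. Hence all vectors $U^jf$ and $\gamma U^jf$ with $|j|\le|n|$ lie in some $\G_a$ with $a$ independent of $b$. If $b$ is small compared to $a$, then $H$ and $H'$ map $\G_a$ to $L_2$, and a shift of contours allows one to transpose them in the pairing with $\G$. Pairing with $\G$, we see that $H'\gamma=\gamma H$ holds on the vectors $U^jf$. The identity $H\Phi=\Phi H'$ holds pointwise by Lemma~\ref{L1}. So $HU^nf=U^nHf$, and \eqref{comm2} follows.
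\end{proof}

\subsection{Bounds}

\begin{proposition}\label{P2}
There are constants $\ve,C>0$ and a symmetric operator $H$ of the form \eqref{H}, for the chain or for its dual, such that
\begin{equation}\label{energy}
\bigl\|e^{\ve|p|}\,U^nf\bigr\|^2\le\langle f,(H+C)f\rangle,\qquad f\in\G,\quad n\in\Z .
\end{equation}
\end{proposition}

\begin{proof}
Passing to the dual chain if necessary, we assume $b\le1$. Put $h_\mu=a_\mu$ for short roots $\mu$ and
\begin{equation}
h_0=(q+q^{-1})\sum_iy_i+\sum_{\{i,j\}}y_iy_j ,
\end{equation}
where the sums run over short simple roots and over adjacent pairs of short simple roots. All other $h_\mu$ are zero.

\smallskip
{\bf 1.} We show that
\begin{equation}\label{hh}
h'_\mu=h_{-\mu}.
\end{equation}
Regard a term $h_{\mu,\beta}y^\beta$ as an arrow $\mu\to\mu+\beta$ of weight $h_{\mu,\beta}$. For a short root $\mu$ we have $|\mu_i|\le1$ unless $\mu=\pm\al_i$. For a short simple root
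\begin{equation}\label{a-al}
a_{-\al_i}=1+(q+q^{-1})\,y_i+y_i^2 .
\end{equation}
The arrows from any other short root $\mu$ end at $\nu=\mu+\sum_{i\in I}\al_i$, where $\mu_i=-1$ for all $i\in I$. Then
\begin{equation*}
\nu^2=2+2\sum_{i<j,\ i,j\in I}\al_i\cdot\al_j .
\end{equation*}
So either the roots from $I$ are pairwise orthogonal or $\nu=0$. In the first case $\nu$ is a short root with $\nu_i=1$ for $i\in I$. In the second case $2=\mu^2=\sum_{i\in I}d_i$, so that $I$ is an adjacent pair of short roots.

Thus, besides the arrows of weight $1$ with orthogonal $I$, there are only the arrows
\begin{equation*}
-\al_i\to\al_i,\qquad -\al_i-\al_j\to0,\qquad 0\to\al_i+\al_j
\end{equation*}
of weight $1$ and the arrows $-\al_i\to0$, $0\to\al_i$ of weight $q+q^{-1}$. The whole list is invariant under the reversal $(\mu\to\nu)\mapsto(-\nu\to-\mu)$. By \eqref{H'} this is \eqref{hh}.

\smallskip
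{\bf 2.} Let $b<1$. Each arrow corresponds to a monomial $e^\ell=T^{\mu/2}y^\beta T^{\mu/2}$. Let $\Q$ be the intersection of the domains of all these $e^{\ell/2}$, with the graph norm. The form
\begin{equation}
\mathfrak h(f)=\langle f,Hf\rangle=\sum_\mu\int_{\R^r}dx\;h_\mu(y)\,|f(x-\imath b\mu/2)|^2
\end{equation}
extends by continuity from $\G$ to $\Q$. Define $\Q'$ and $\mathfrak h'$ in the same way from $H'$. Then $\gamma\Q=\Q'$ and $\mathfrak h'(\gamma f)=\mathfrak h(f)$.

For a short root $\mu$ the shift by $\imath b\mu/2$ changes $s_i$ by $\imath b_i\mu_i/2$. We have $b_i|\mu_i|<b_i+b_i^{-1}$, because $|\mu_i|=2$ occurs only when $b_i=b<1$. So the shift meets no zeros or poles of $\Phi$. Hence $\Phi\G\subset\Q$, and by \eqref{phi-eq}, \eqref{a}
\begin{equation*}
a_\mu(y)\,|\Phi(x-\imath b\mu/2)|^2=a_{-\mu}(y),\qquad x\in\R^r .
\end{equation*}
Together with \eqref{hh} this gives $\mathfrak h(\Phi f)=\mathfrak h'(f)$ for $f\in\G$. Since $q+q^{-1}>-2$, the function \eqref{a-al} is comparable with $(1+y_i)^2$. So the same identity shows that $\Phi$ is bounded from $\Q'$ to $\Q$. Likewise $\Phi^{-1}$ is bounded from $\Q$ to $\Q'$. We conclude that
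\begin{equation}\label{cons}
U\Q=\Q,\qquad \mathfrak h(Uf)=\mathfrak h(f).
\end{equation}

{\bf 3.} For a short simple root put
\begin{equation*}
L_i=T^{\al_i/2}+T^{-\al_i/2}+T^{-\al_i/4}\,y_i\,T^{-\al_i/4}.
\end{equation*}
By \eqref{Weyl}
\begin{equation*}
L_i^2-2=T^{\al_i}+T^{-\al_i/2}\,a_{-\al_i}\,T^{-\al_i/2}+(q+q^{-1})\,y_i .
\end{equation*}
These expressions absorb all terms of $H$ with the coefficient $q+q^{-1}$, which may be negative. The difference $H-\sum_i(L_i^2-2)$ is a sum of positive operators $e^\ell$. It contains $T^\mu$ for every short root $\mu$ different from all $\pm\al_i$. As forms on $\G$,
\begin{equation*}
L_i^2+1\ge L_i\ge T^{\al_i/2}+T^{-\al_i/2},\qquad T^\mu+1\ge T^{\mu/2}.
\end{equation*}
Short roots span $\R^r$, so
\begin{equation*}
\mathfrak h(f)+C\|f\|^2\ge\sum_{\mu\ \mathrm{short}}\langle f,T^{\mu/2}f\rangle\ge\bigl\|e^{\ve|p|}f\bigr\|^2,
\end{equation*}
where $C$ and $\ve/b$ depend only on $R$. The inequality between the outer terms extends to $\Q$, and \eqref{cons} gives \eqref{energy} for $b<1$. As $b\to1$, the vector $U^nf$ converges in $L_2$ and the right side of \eqref{energy} converges. Fatou's lemma gives the case $b=1$.
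\end{proof}

\begin{corollary}\label{C1}
For each $N$ there is a continuous seminorm $\|\cdot\|_{(N)}$ on $\SC$ such that
\begin{equation}
\|\langle p\rangle^NU^nf\|\le\|f\|_{(N)},\qquad \|\langle x\rangle^NU^nf\|\le\langle n\rangle^{N+1}\|f\|_{(N)},\qquad n\in\Z .
\end{equation}
In particular, the powers of $U$ grow at most polynomially on $\SC$.
\end{corollary}

\begin{proof}
Below $\varrho\ge1$, the number $M$ is arbitrary, and the implied constants are bounded by Schwartz seminorms of $f$. Let $f_\varrho$ be the Hermite expansion of $f$ truncated at degree $\varrho^2$. Then $\|f-f_\varrho\|=O(\varrho^{-M})$. Creation and annihilation operators give $\|x_j^kf_\varrho\|\le C^k(\varrho^2+k)^{k/2}\|f\|$, and the same for $p_j$. Summing the exponential series, we get $|\langle f_\varrho,Hf_\varrho\rangle|\le Ce^{C\varrho}\|f\|^2$. We apply \eqref{energy} to $f_\varrho$ in the region $|p|>C'\varrho$ with large $C'$ and then rescale $\varrho$. The result is
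\begin{equation}\label{tail}
\|1_{|p|>\varrho}\,U^nf\|=O(\varrho^{-M})
\end{equation}
uniformly in $n$. This proves the first bound.

Let $0\le\eta\le1$ be smooth, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. Integration by parts shows that outside the ball of radius $3\varrho$ the convolution kernel of $\gamma^{\pm1}\eta(p/\varrho)$ has $L_1$ norm $O(\varrho^{-M})$. Since $|\Phi|=1$, from \eqref{tail} we obtain for all $t>0$
\begin{equation*}
\|1_{|x|>t+3\varrho}\,U^{n\pm1}f\|\le\|1_{|x|>t}\,U^nf\|+O(\varrho^{-M}).
\end{equation*}
Hence the norm of $U^nf$ in the region $|x|>(3|n|+1)\varrho$ is $O(\langle n\rangle\varrho^{-M})$. This proves the second bound.
\end{proof}

The next bound expresses that the walls of the chamber are repulsive. Denote
\begin{equation}
u_i(x)=u_{b_i}(s_i),\qquad u_b=\frac{1}{2\pi\imath}\,\frac{\vf_b'}{\vf_b}.
\end{equation}
By Lemma~\ref{LA} the function $u_b$ is positive and decreasing, and $|u_b''|\le Cu_b$.

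\begin{proposition}\label{P3}
For $f\in\SC$ and $i=1,\dots,r$
\begin{equation}\label{decay}
\sum_{n\in\Z}\int_{\R^r}dx\;(u_i+u_i^3)\,|U^nf|^2<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Use $s_1,\dots,s_r$ as coordinates and put $k=(2\pi\imath)^{-1}\partial_{s_i}$, $u=u_i$. The operator $k$ commutes with $\gamma$, and $\Phi^{-1}k\Phi=k+u$. For $g_n=\Phi^{-1}U^nf=\gamma U^{n-1}f$ we get
\begin{equation*}
\langle U^nf,k^mU^nf\rangle-\langle U^{n-1}f,k^mU^{n-1}f\rangle=\bigl\langle g_n,\bigl((k+u)^m-k^m\bigr)g_n\bigr\rangle .
\end{equation*}
By Corollary~\ref{C1} the sums of the left side over all intervals of $n$ are bounded. Since $|g_n|=|U^nf|$, the case $m=1$ gives \eqref{decay} for the term $u$. The term $u^3$ then follows from the case $m=3$, because
\begin{equation*}
(k+u)^3-k^3=3\Bigl(k+\frac u2\Bigr)u\Bigl(k+\frac u2\Bigr)+\frac{u^3}{4}-\frac{u''}{4\pi^2}\ \ge\ \frac{u^3}{4}-Cu .\qedhere
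\end{equation*}
\end{proof}

\section{Wave operators}

Let $\mathcal H_\pm\subset L_2$ be the subspace of functions with Fourier transform supported in the closure of $\pm\CC$.

\begin{proposition}\label{P4}
The strong limits
\begin{equation}
\Omega_\pm=\lim_{n\to\pm\infty}U^{-n}\gamma^n\colon\ \mathcal H_\pm\to L_2
\end{equation}
exist, map $\mathcal H_\pm$ unitarily onto $L_2$ and satisfy $U\Omega_\pm=\Omega_\pm\gamma$.
\end{proposition}

\begin{proof}
For $\hat g\in C_c^\infty(\pm\CC)$ the increments of $U^{-n}\gamma^ng$ have norms $\|(\Phi-1)\gamma^ng\|$. These are summable as $n\to\pm\infty$ by \eqref{free} and Lemma~\ref{LA}. So the limits exist, are isometric and intertwine $\gamma$ with $U$. To prove surjectivity, we show that for $f\in\SC$ the sequence $\gamma^{-n}U^nf$ converges to an element of $\mathcal H_\pm$.

\smallskip
{\bf 1.} Let $g\in L_2$ be $W$-antisymmetric, with $\hat g$ supported in a ball of radius $\varrho$. We claim that
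\begin{equation}\label{smooth}
\sum_{n\in\Z}\bigl\|\langle s_i\rangle^{-3/2}\,\gamma^ng\bigr\|^2\le C_\varrho\|g\|^2 .
\end{equation}
The evolution in the directions orthogonal to $\al_i$ does not change these norms. So it is enough to consider an odd function of one variable $s$, for which
\begin{equation*}
[\gamma^ng](s)=2\imath\int_0^\varrho dk\;\hat g(k)\,\sin(2\pi ks)\,e^{-2\pi\imath nk^2}.
\end{equation*}
Take $k^2$ as the integration variable and apply Parseval's identity on each unit interval. This gives
\begin{equation*}
\sum_n|[\gamma^ng](s)|^2\le C\int_0^\varrho dk\;|\hat g(k)|^2\,\frac{\sin^2(2\pi ks)}{k}\le C'\,|s|\,\|g\|^2 .
\end{equation*}
Integration with the weight $\langle s\rangle^{-3}$ proves \eqref{smooth}.

\smallskip
{\bf 2.} Put $A=\sum_{w}\det(w)\,w$ and $G_n=\gamma^{-n}AU^nf$. The operator $A$ commutes with $\gamma$, so for $g$ as above
\begin{equation*}
\langle g,\,G_n-G_{n-1}\rangle=|W|\,\bigl\langle\gamma^ng,\,(1-\Phi^{-1})\,U^nf\bigr\rangle .
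\end{equation*}
By Lemma~\ref{LA} we have $|1-\Phi^{-1}|\le C\sum_i\langle s_i\rangle^{-3/2}(u_i+u_i^3)^{1/2}$. The Cauchy--Schwarz inequality and \eqref{smooth} yield
\begin{equation*}
\bigl\|1_{|p|\le\varrho}\,(G_n-G_m)\bigr\|^2\le C'_\varrho\sum_{i}\sum_{m<j\le n}\int_{\R^r}dx\;(u_i+u_i^3)\,|U^jf|^2 .
\end{equation*}
By Proposition~\ref{P3} the sequence $1_{|p|\le\varrho}\,G_n$ converges as $n\to\pm\infty$. By \eqref{tail} the remaining part of $G_n$ is small for large $\varrho$, uniformly in $n$. Hence $G_n$ has limits $G_\pm$.

\smallskip
{\bf 3.} Outside $\CC$ the function $\sum_iu_i$ is bounded below by a positive constant. So \eqref{decay} implies that the norm of $U^nf$ outside $\CC$ tends to zero. Using \eqref{free2}, we find for $n\to\pm\infty$
\begin{equation*}
U^nf=1_\CC(x)\,AU^nf+o(1)=1_\CC(x)\,\gamma^nG_\pm+o(1)=\gamma^n\,1_{\pm\CC}(p)\,G_\pm+o(1).\qedhere
\end{equation*}
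\end{proof}

The vectors $\gamma^ng$ with $\hat g\in C_c^\infty$ do not belong to $\G$. To apply Hamiltonians we approximate them.

\begin{lemma}\label{L2}
Let $\hat g\in C_c^\infty(\pm\CC)$. There are $f_n\in\G$ such that for any operator $H$ of the form \eqref{H}
\begin{equation}
\|f_n-\gamma^ng\|\to0,\qquad \|Hf_n-\gamma^nH_0\,g\|\to0,\qquad n\to\pm\infty,
\end{equation}
where $H_0=\sum_\mu h_{\mu,0}T^\mu$.
\end{lemma}

\begin{proof}
Take a compact neighbourhood $K\subset\pm\CC$ of the support of $\hat g$. Let $\theta_n$ be the convolution of $1_{nK}$ with $e^{-\pi x^2}$ and put $f_n=\theta_n\gamma^ng$. Then $f_n\in\G$ and
\begin{equation*}
T^\mu f_n=\theta_n(x-\imath b\mu)\,\gamma^nT^\mu g .
\end{equation*}
The functions $\theta_n(x-\imath b\mu)$ are uniformly bounded. They tend to $1$ uniformly on $nK'$ for any compact $K'$ in the interior of $K$. Together with \eqref{free} this settles the terms with $\beta=0$. For $\beta\ne0$ we use
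\begin{equation*}
\sup_{x\in\R^r}\bigl|y^\beta\,\theta_n(x-\imath b\mu)\bigr|\le C\sup_{x\in nK}e^{-2\pi b\,\beta\cdot x}\to0 .\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{P5}
The operator $H_V$ with domain $\G$ has exactly one self-adjoint extension that commutes with $U$. For both signs this extension equals $\Omega_\pm\,\chi_V(p)\,\Omega_\pm^{-1}$.
\end{proposition}

\begin{proof}
On the linear span of the spaces $U^n\G$ define $\mathbf H\,U^nf=U^nH_Vf$. By Proposition~\ref{P1} this operator is well defined and symmetric. Every extension of $H_V$ that commutes with $U$ extends $\mathbf H$. In the notation of Lemma~\ref{L2}
\begin{equation*}
U^{-n}f_n\to\Omega_\pm g,\qquad \mathbf H\,U^{-n}f_n\to\Omega_\pm\,\chi_V(p)\,g .
\end{equation*}
By Proposition~\ref{P4} the operator $\Omega_\pm\chi_V(p)\Omega_\pm^{-1}$ is self-adjoint in $L_2$ and commutes with $U$. The vectors $\Omega_\pm g$ form a core for it. So the closure of $\mathbf H$ is a symmetric extension of this self-adjoint operator, and the two coincide.
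\end{proof}

\begin{corollary}\label{C2}
There is a measurable function $\sigma$ on $\CC$ with $|\sigma|=1$ such that for all $\phi\in C_c^\infty(\CC)$
\begin{equation}
\Omega_-\int_\CC d\la\;\phi(\la)\,e^{2\pi\imath\,w_0\la\cdot x}=\Omega_+\int_\CC d\la\;\sigma(\la)\,\phi(\la)\,e^{2\pi\imath\la\cdot x}.
\end{equation}
\end{corollary}

\begin{proof}
Identify both $\mathcal H_\pm$ with $L_2(\CC)$ as in this formula. By Proposition~\ref{P5} the unitary operator $\Omega_+^{-1}\Omega_-$ commutes with multiplication by every $\chi_V$. Characters separate the points of $\CC$, so they generate the maximal abelian algebra $L_\infty(\CC)$.
\end{proof}

\section{Wave functions, inversion formula and unitarity}

\subsection{Statements}

Let $\psi_\la(x)$ be a function smooth in $x\in\R^r$ and in regular $\la\in\R^r$. We call it \emph{moderate} if $\partial_\la^m\partial_x^k\psi=O(\langle x\rangle^{|m|})$ for all multi-indices $m,k$. For a unit vector $\xi$ we write $\psi\simeq_\xi\psi'$ if all derivatives of $\psi-\psi'$ are $O(|x|^{-\infty})$ in some open cone containing $\xi$. All these bounds are required to be locally uniform in $\la$. For $\xi$ in the closed chamber $\overline\CC$ put $I(\xi)=\{i:\al_i\cdot\xi=0\}$.

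The next theorem is recursive in the rank. Suppose that it holds for ranks smaller than $r$, and let $I$ be a proper subset of simple roots. Denote by $W_I$ its Weyl group, and by $\Phi_I$, $c_I$ the products of those factors of $\Phi$, $c$ that belong to the root system generated by $I$. The operator $U_I=\Phi_I\gamma$ is the tensor product of the Dehn twists of the irreducible components and of the free Gaussian in the orthogonal directions. A component made of long roots has the parameter $b\sqrt d$.

Let $\Psi^{(I)}_\la$ be the product of the wave functions of the components and of the plane wave in the orthogonal directions. Define the \emph{constant term}
\begin{equation}\label{ct}
\Psi^I_\la(x)=\sum_{w\in W_I\backslash W}\frac{c(w\la)}{c_I(w\la)}\,\Psi^{(I)}_{w\la}(x).
\end{equation}
The ratio $c/c_I$ is $W_I$-invariant, so this sum is well defined and $W$-invariant in $\la$. In particular,
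\begin{equation}
\Psi^\varnothing_\la(x)=\sum_{w\in W}c(w\la)\,e^{2\pi\imath\,w\la\cdot x}.
\end{equation}
For $\phi\in C_c^\infty(\CC)$ and $w\in W$ introduce the free wave packets
\begin{equation}\label{gw}
g_w(x)=\int_\CC d\la\;\phi(\la)\,c(w\la)\,e^{2\pi\imath\,w\la\cdot x}.
\end{equation}

\begin{theorem}\label{T1}
For every $R$ and $b>0$ there is a unique moderate function $\Psi_\la(x)$ such that $U\Psi_\la=\gamma(\la)\Psi_\la$ in $\SC'$ and
\begin{equation}\label{as}
\Psi\simeq_\xi\Psi^{I(\xi)}\quad\text{for }\ \xi\in\overline\CC,\qquad\qquad \Psi\simeq_\xi0\quad\text{for }\ \xi\notin\overline\CC .
\end{equation}
It is $W$-invariant in $\la$, and for all $\phi\in C_c^\infty(\CC)$
\begin{equation}\label{pack}
\int_\CC d\la\;\phi(\la)\,\Psi_\la=\Omega_+\,g_1=\Omega_-\,g_{w_0}.
\end{equation}
\end{theorem}

Define the spectral transform by
\begin{equation}
[\F f](\la)=\int_{\R^r}dx\;\overline{\Psi_\la(x)}\,f(x),\qquad f\in\SC .
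\end{equation}

\begin{theorem}\label{T2}
The transform $\F$ extends to a unitary isomorphism of $L_2(\R^r)$ onto $L_2(\CC,\Delta)$. For $f\in\G$ and $x\in\R^r$
\begin{equation}\label{inv}
f(x)=\int_\CC d\la\;\Delta(\la)\,\Psi_\la(x)\,[\F f](\la),
\end{equation}
and the integral converges absolutely.
\end{theorem}

\begin{theorem}\label{T3}
For each $V$ the unique self-adjoint extension of $H_V$ commuting with $U$ is $\F^{-1}\chi_V\F$. For all regular $\la$ and $f\in\G$
\begin{equation}\label{eig}
[\F H_Vf](\la)=\chi_V(\la)\,[\F f](\la).
\end{equation}
The same holds, with the same $\F$, for the Hamiltonians of the dual chain. Their eigenvalues are the characters $\sum_\mu\dim V^\vee_\mu\,e^{2\pi\mu\cdot\la/b}$ of the Langlands dual algebra. The scattering function of Corollary~\ref{C2} equals
\begin{equation}\label{Smat}
\sigma(\la)=\prod_{\al>0}\frac{S(-\imath\,\al^\circ\cdot\la\,|\,b_\al)}{S(\imath\,\al^\circ\cdot\la\,|\,b_\al)} .
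\end{equation}
\end{theorem}

In particular, the two families commute in the sense of spectral projections, and each of them has simple joint Lebesgue spectrum $\overline\CC$. In the language of distributions Theorem~\ref{T2} gives the relations of orthogonality and completeness
\begin{equation}
\begin{aligned}
&\int_{\R^r}dx\;\overline{\Psi_\la(x)}\,\Psi_\nu(x)=\Delta^{-1}(\la)\,\delta(\la-\nu),\qquad \la,\nu\in\CC,\\
&\int_\CC d\la\;\Delta(\la)\,\Psi_\la(x)\,\overline{\Psi_\la(x')}=\delta(x-x').
\end{aligned}
\end{equation}

\subsection{Rank one}

In rank one the wave function is that of Kashaev \cite{Kas}, written in other variables. We verify the properties we need. Put $s=\al\cdot x$, $\la=\kappa\al$, $B=b+b^{-1}$ and
\begin{equation}\label{r1}
\psi_\pm(s)=\int_{\R-\imath\eta}dk\;\frac{e^{\pm\pi\imath(k^2-\kappa^2)}\,e^{2\pi\imath ks}}{S(\imath k+\imath\kappa|b)\,S(\imath k-\imath\kappa|b)},\qquad \Psi_\la=\psi_+ ,
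\end{equation}
with small $\eta>0$. By \eqref{S-as} the integrand is $O(e^{\pi(4\eta-B)|\Re k|})$. So $\psi_\pm$ decay exponentially as $s\to-\infty$. Moving the contour up across the poles $k=\pm\kappa$, we get for $s\to+\infty$ and some $\ve>0$
\begin{equation}\label{r1as}
\psi_\pm(s)=c(\la)\,e^{2\pi\imath\kappa s}+c(-\la)\,e^{-2\pi\imath\kappa s}+O(e^{-\ve s}).
\end{equation}
These estimates can be differentiated in $s$ and $\kappa$. Hence $\Psi$ is moderate and satisfies \eqref{as}.

Clearly $\gamma\psi_+=\gamma(\la)\psi_-$. So the equation $U\Psi_\la=\gamma(\la)\Psi_\la$ means that the function
\begin{equation*}
\delta=\psi_+-\vf_b\,\psi_-
\end{equation*}
vanishes. Since $\delta(s)$ is analytic in $b$, we may assume that $b$ is small. Then we can take $\eta=2$. The function $\delta$ is holomorphic for $|\Im s|\le1$. By \eqref{r1as} and \eqref{phi-b}, in this strip it is $O(e^{-\ve\Re s})$ at $+\infty$ and $O(e^{2\pi\Re s})$ at $-\infty$. Thus its Fourier transform $\hat\delta(k)$ is holomorphic and bounded in a neighbourhood of the strip $-b\le\Im k\le0$.

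Put $E=2\ch2\pi b\kappa$. In terms of the Fourier transform, the equation $L\psi=E\psi$ for the operator \eqref{L} reads
\begin{equation}\label{first}
e^{-2\pi b(k-\imath b/2)}\,\hat\psi(k-\imath b)=(E-2\ch2\pi bk)\,\hat\psi(k).
\end{equation}
By \eqref{S-diff} it is satisfied by the coefficient $\hat\psi_+$ of $e^{2\pi\imath ks}$ in \eqref{r1}. Hence $L\psi_+=E\psi_+$, and in the same way $L'\psi_-=E\psi_-$. Since $L\vf_b=\vf_bL'$, the function $\hat\delta$ also satisfies \eqref{first}. Therefore $\hat\delta/\hat\psi_+$ extends to an entire $\imath b$-periodic function. It vanishes at $k=\kappa$ and is $O(e^{\pi B|\Re k|})$. As $B<2/b$, it is zero.

Finally, by \eqref{r1as} and \eqref{free}
\begin{equation*}
U^n\int d\la\;\phi\,\Psi_\la=\int d\la\;\phi\,\gamma(\la)^n\,\Psi_\la=1_{s>0}\,\gamma^n(g_1+g_{w_0})+o(1).
\end{equation*}
Up to $o(1)$ this equals $\gamma^ng_1$ for $n\to+\infty$ and $\gamma^ng_{w_0}$ for $n\to-\infty$. This proves \eqref{pack}.

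\subsection{Proof of Theorem \ref{T1}}

The difference of two solutions is an eigenvector of $U$ in $\SC$. By Proposition~\ref{P4} the operator $U$ has no eigenvectors, which proves uniqueness. It remains to construct $\Psi_\la$ for $r\ge2$ and $\la\in\CC$. We then extend it in $\la$ by $W$-invariance.

\smallskip
{\bf 1.} \emph{Approximate eigenfunction.} The functions $\Psi^I$ are moderate and satisfy $U_I\Psi^I_\la=\gamma(\la)\Psi^I_\la$. They are compatible in the following sense. If $\al_j\cdot\xi'>0$ for all $j\notin I$, then
\begin{equation}\label{trans}
\Psi^I\simeq_{\xi'}\Psi^{I(\xi')}\quad\text{for }\ \xi'\in\overline\CC,\qquad\qquad \Psi^I\simeq_{\xi'}0\quad\text{for }\ \xi'\notin\overline\CC .
\end{equation}
To see this, apply \eqref{as} to each component of $I$ on which $\xi'$ has a nonzero projection. The remaining components lie in $I(\xi')$. The coefficients in \eqref{ct} then multiply to those of $\Psi^{I(\xi')}$.

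Choose a finite family of smooth functions $\zeta_\xi$, labelled by unit vectors, that vanish near the origin, and for $|x|\ge1$ are homogeneous of degree zero and sum to $1$. We require that $\al_j\cdot x$ has the strict sign of $\al_j\cdot\xi$ on the support of $\zeta_\xi$ whenever $\al_j\cdot\xi\neq0$. Put
\begin{equation}
\Theta_\la(x)=\sum_{\xi\in\overline\CC}\zeta_\xi(x)\,\Psi^{I(\xi)}_\la(x).
\end{equation}
This function is moderate, and by \eqref{trans} it satisfies \eqref{as}.

The operator $\gamma$ preserves the relation $\simeq_\xi$ between moderate functions. Indeed, up to a constant it is the convolution with $e^{\pi\imath z^2}$, and integration by parts gains any negative power of $\langle z\rangle$. By Lemma~\ref{LA} multiplication by $\Phi$ also preserves this relation, and $\Phi\simeq_\xi\Phi_{I(\xi)}$ for $\xi\in\overline\CC$. Hence
\begin{equation}
\tau_\la=\bigl(U-\gamma(\la)\bigr)\,\Theta_\la
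\end{equation}
satisfies $\tau\simeq_\xi0$ for every $\xi$. By compactness of the sphere, $\tau_\la$ is a smooth function of $\la$ with values in $\SC$.

\smallskip
{\bf 2.} \emph{Wave packets.} For $\phi\in C_c^\infty(\CC)$ put
\begin{equation*}
J_n\phi=\int d\la\;\phi(\la)\,\gamma(\la)^n\,\Theta_\la,\qquad Z_n\phi=\int d\la\;\phi(\la)\,\gamma(\la)^n\,\tau_\la .
\end{equation*}
We claim that in $L_2$
\begin{equation}\label{Jn}
J_n\phi-\gamma^ng_1\to0\quad(n\to+\infty),\qquad J_n\phi-\gamma^ng_{w_0}\to0\quad(n\to-\infty).
\end{equation}
The wave operators of $U_I$ are tensor products of the wave operators of its components. So the analogue of \eqref{pack} holds for $\Psi^{(I)}$, first for product test functions and then for all by continuity. It gives
\begin{equation*}
\int d\la\;\phi(\la)\,\gamma(\la)^n\,\Psi^I_\la=\sum_w\gamma^ng_w+o(1),\qquad n\to\pm\infty,
\end{equation*}
where $w$ runs over the elements for which all $\pm\al_i$, $i\in I$, are positive on $w\CC$. By \eqref{free} the packet $\gamma^ng_w$ concentrates in the cone $\pm w\CC$. For $I=I(\xi)$ this cone meets the support of $\zeta_\xi$ only if it equals $\CC$. On $\CC\cap\{|x|\ge1\}$ we have $\sum_{\xi\in\overline\CC}\zeta_\xi=1$, and \eqref{Jn} follows.

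Since $UJ_n-J_{n+1}=Z_n$, summation of the increments of $U^{-n}J_n\phi$ yields
\begin{equation}\label{Kpm}
\Omega_+g_1=J_0\phi+K_+\phi,\qquad \Omega_-g_{w_0}=J_0\phi+K_-\phi,
\end{equation}
where
\begin{equation}
K_+\phi=-\sum_{n\ge0}U^{-n-1}Z_n\phi,\qquad K_-\phi=\sum_{n<0}U^{-n-1}Z_n\phi .
\end{equation}
The phase $n\la^2$ has no critical points in $\CC$, so $Z_n\phi=O(|n|^{-\infty})$ in $\SC$. By Corollary~\ref{C1} both series converge in $\SC$ and depend continuously on $\phi$.

\smallskip
{\bf 3.} \emph{The two corrections agree.} Fix $\la_0\in\CC$ and let $\phi$ be supported in the ball $|\la-\la_0|<|\la_0|/4$. Put $\phi_a=e^{-2\pi\imath a\cdot\la}\phi$. The gradient of the phase in $Z_n\phi_a$ is $-2\pi(a+n\la)$. If $n\,a\cdot\la_0\ge0$, then on the support of $\phi$
\begin{equation*}
|a+n\la|\ge\frac{|a|+|n|\,|\la_0|}{\sqrt2}-\frac{|n|\,|\la_0|}{4}.
\end{equation*}
In this case $Z_n\phi_a=O\bigl((1+|a|+|n|)^{-\infty}\bigr)$ in $\SC$. By Corollary~\ref{C1}
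\begin{equation}\label{Ka}
K_\pm\phi_a=O(\langle a\rangle^{-\infty})\quad\text{in }\SC,\qquad\text{provided}\quad\pm a\cdot\la_0\ge0 .
\end{equation}
On the other hand, by \eqref{Kpm} and Corollary~\ref{C2}
\begin{equation*}
\|K_+\phi_a-K_-\phi_a\|^2=\int_\CC d\la\;\bigl|c(\la)-\sigma(\la)\,c(w_0\la)\bigr|^2\,|\phi(\la)|^2 .
\end{equation*}
The right side does not depend on $a$. Since $r\ge2$, we can send $a$ to infinity orthogonally to $\la_0$. By \eqref{Ka} the left side then tends to zero. Hence $\sigma(\la)=c(\la)/c(w_0\la)$ almost everywhere, and $K_+=K_-=:K$.

\smallskip
{\bf 4.} \emph{Exact eigenfunction.} Now \eqref{Ka} shows that $K\phi_a$ decays rapidly in $\SC$ as $a\to\infty$ in all directions. So $K$ is an $\SC$-valued distribution on $\CC$ whose localizations have rapidly decaying Fourier transforms. By Fourier inversion
\begin{equation*}
K\phi=\int_\CC d\la\;\phi(\la)\,\rho_\la
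\end{equation*}
with a smooth $\SC$-valued function $\rho_\la$. The function $\Psi_\la=\Theta_\la+\rho_\la$ is moderate and satisfies \eqref{as}. The formulas \eqref{Kpm} become \eqref{pack}. From \eqref{pack} and $U\Omega_+=\Omega_+\gamma$ we obtain $U\Psi_\la=\gamma(\la)\Psi_\la$. \hfill$\Box$

\subsection{Proofs of Theorems \ref{T2} and \ref{T3}}

Pairing \eqref{pack} with $f\in\SC$, we find
\begin{equation}\label{FO}
[\F f](\la)=\overline{c(\la)}\;\widehat{\Omega_+^{-1}f}(\la),\qquad \la\in\CC .
\end{equation}
Since $|c|^{-2}=\Delta$, unitarity of $\F$ follows from Proposition~\ref{P4}. Proposition~\ref{P5} then gives the statement on self-adjoint extensions. It also gives \eqref{eig} for almost all $\la$, and both sides of \eqref{eig} are continuous. The dual chain has the same $U$ and $c$, hence the same $\F$. Comparing \eqref{pack} with Corollary~\ref{C2} and using $c(w_0\la)=c(-\la)$, we get \eqref{Smat}. This proves Theorem~\ref{T3} and the first part of Theorem~\ref{T2}.

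It remains to prove \eqref{inv}. For $\phi\in C_c^\infty(\CC)$ the formulas \eqref{pack} and \eqref{FO} give
\begin{equation}\label{Finv}
\F^{-1}\phi=\int_\CC d\la\;\Delta(\la)\,\phi(\la)\,\Psi_\la=\Omega_+g,\qquad \hat g=\phi/\bar c .
\end{equation}
Apply \eqref{energy} to the vectors $U^{-n}f_n\to\Omega_+g$, with $f_n$ from Lemma~\ref{L2}. In the limit we obtain, for some $A>0$,
\begin{equation*}
\bigl\|e^{\ve|p|}\,\F^{-1}\phi\bigr\|^2\le\langle g,(H_0+C)g\rangle\le C'\int_\CC d\la\;\Delta(\la)\,e^{A|\la|}\,|\phi(\la)|^2 .
\end{equation*}
The norm on the left dominates the supremum norm. By \eqref{Finv} and duality
\begin{equation}\label{Carl}
\sup_{x\in\R^r}\int_\CC d\la\;\Delta(\la)\,e^{-A|\la|}\,|\Psi_\la(x)|^2<\infty .
\end{equation}
Hence the first equality in \eqref{Finv} extends to all $\phi\in L_2(\CC,e^{A|\la|}\Delta)$, with an absolutely convergent integral that is continuous in $x$.

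Now let $f\in\G$. By \eqref{eig} we have $\chi_V^m\,\F f=\F H_V^mf\in L_2(\CC,\Delta)$ for all $m$. For a nontrivial module $V$ the function $\chi_V$ grows exponentially in all directions. So $\F f\in L_2(\CC,e^{A|\la|}\Delta)$, and \eqref{inv} follows. \hfill$\Box$

\appendix
\section{Double sine function}\label{A}

We write $S(z)=S(z|b)$ and $B=b+b^{-1}$. The following facts are collected in \cite[Appendix A]{BK}. The function $S$ is meromorphic, with zeros at $-mb-nb^{-1}$ and poles at $B+mb+nb^{-1}$ for $m,n\ge0$. It is real on the real line, $S'(0)=2\pi$, and
\begin{gather}
S(z)=2\sin(\pi b^{\pm1}z)\,S(z+b^{\pm1}),\label{S-diff}\\
S(z)\,S(B-z)=1,\qquad S(z)\,S(-z)=-4\sin(\pi bz)\sin(\pi b^{-1}z).\label{S-refl}
\end{gather}
For $0<\Re z<B$
\begin{equation}\label{S-int}
\ln S(z)=\int_0^\infty\frac{dt}{2t}\Bigl(\frac{\sh(2z-B)t}{\sh(bt)\,\sh(t/b)}-\frac{2z-B}{t}\Bigr).
\end{equation}
For bounded $\Re z$ and $\Im z\to\pm\infty$
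\begin{equation}\label{S-as}
S(z)=\exp\Bigl(\pm\frac{\pi\imath}{2}\Bigl[\Bigl(z-\frac B2\Bigr)^2-\frac{b^2+b^{-2}}{12}\Bigr]\Bigr)\bigl(1+O(e^{-\ve|z|})\bigr)
\end{equation}
with some $\ve>0$. This holds locally uniformly in $b$ with $\Re b>0$ \cite[Corollary~2.3]{Ra}. Consequently, for $b>0$ the functions $\vf_b^{\pm1}$ are holomorphic in the strip $|\Im s|<B/2$, where $B/2\ge1$. In its closed substrips $\vf_b\to1$ exponentially as $\Re s\to+\infty$, and
\begin{equation}\label{phi-b}
|\vf_b(s)|^{\pm1}\le C\,e^{2\pi|\Im s|\,|\Re s|}.
\end{equation}

\begin{lemma}\label{LA}
On the real line the function $u=u_b$ is positive and decreasing, and $|u^{(m)}|\le C_mu$ for all $m$. The function $\vf_b-1$ and all its derivatives grow at most polynomially and decay exponentially at $+\infty$. Moreover,
\begin{equation}\label{phi-u}
|\vf_b(s)-1|\le C\,\langle s\rangle^{-3/2}\,(u+u^3)^{1/2}.
\end{equation}
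\end{lemma}

\begin{proof}
Differentiating \eqref{S-int} three times, we get
\begin{equation*}
u''(s)=\int_\R dk\;\frac{\pi bk}{\sh\pi bk}\,\frac{\pi k/b}{\sh(\pi k/b)}\,e^{2\pi\imath ks}=[\pi_b*\pi_{1/b}](s),\qquad \pi_b(s)=\frac{\pi b}{2\ch^2\pi bs}.
\end{equation*}
Here $\pi_b$ is an even probability density. Since $u,u'\to0$ at $+\infty$,
\begin{equation*}
u=\max(-s,0)*\pi_b*\pi_{1/b},\qquad \vf_b(s)=\exp\Bigl(-2\pi\imath\int_s^\infty dt\;u(t)\Bigr).
\end{equation*}
So $u$ is positive, strictly decreasing and $O(\langle s\rangle)$, and $u\ge-s$ by Jensen's inequality. The bounds on $u^{(m)}$ follow from $|\pi_b^{(m)}|\le C_m\pi_b$.

A convolution of log-concave functions is log-concave. Hence $u(s+t)\le u(s)\,e^{-\ve t}$ for $s,t\ge0$, with $\ve=-u'(0)/u(0)>0$. This gives the statements on the derivatives of $\vf_b$. It also gives $|\vf_b-1|\le Cu\le C'e^{-\ve s/2}u^{1/2}$ for $s\ge0$. For $s\le0$ we have $|\vf_b-1|\le2$ and $u\ge\max(|s|,u(0))$. Together these prove \eqref{phi-u}.
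\end{proof}

\end{document}
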